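\documentclass[a4paper, oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{bm}
\usepackage{hyperref}
\hypersetup{colorlinks = true, citecolor = blue, linkcolor = blue}

\title[Summing circuits and counting matchings faster]{Summing circuits and counting matchings\\ in $(2-\epsilon)^n$ ring operations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\haf}{haf}
\DeclareMathOperator{\hc}{hc}
\DeclareMathOperator{\imm}{imm}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\HH}{H}
\newcommand{\tp}{{\mathsf T}}
\renewcommand{\setminus}{\smallsetminus}

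\begin{document}

\begin{abstract}
We prove that a polynomial of bounded individual degree, given by an arbitrary arithmetic
circuit of size $s$, can be summed over $\{0,1\}^n$ with $(2-\epsilon)^n\poly(s)$ operations
over any commutative ring. With only oracle access to the polynomial, $2^n$ evaluations are
necessary. We obtain the same bound for the coefficient of $x_1\cdots x_n$ in the product of
such a polynomial with a generating polynomial of hafnians.

Consequently, the hafnian of a $2n\times 2n$ matrix and the Hamiltonian cycle polynomial of an
$n\times n$ matrix have division-free arithmetic circuits of size $O((2-\epsilon)^n)$.
Such circuits were known for the permanent (Curticapean, 2026), whereas the algorithms of Li
(ICALP 2026) and of Fan and Kang (2026) for these two polynomials use table lookups over finite
fields. The bound also holds for fermionants with a fixed integer parameter, for immanants with
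a bounded Durfee square, and for sums of products of boundedly many principal minors.

The main tool is a data structure that replaces the lookup tables by depth reduction and
Strassen's algorithm.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a commutative ring. The \emph{exponential sum} of a polynomial
$P\in R[x_1,\dots,x_n]$ is
\[
    \Sigma(P)=\sum_{\xi\in\{0,1\}^n}P(\xi).
\]
For an $n\times n$ matrix $M$ and a permutation $\sigma\in S_n$ with $c(\sigma)$ cycles, put
$M_\sigma=\prod_i M_{i,\sigma(i)}$. The permanent, the Hamiltonian cycle polynomial, and the
hafnian of a symmetric $2n\times 2n$ matrix $A$ are
\[
    \per M=\sum_{\sigma}M_\sigma,\qquad
    \hc M=\sum_{c(\sigma)=1}M_\sigma,\qquad
    \haf A=\sum_{\pi}\prod_{\{u,v\}\in\pi}A_{u,v},
\]
where $\pi$ ranges over the perfect matchings of the index set of $A$.
By inclusion--exclusion, each of the three is the exponential sum of a polynomial with a small
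circuit, and so can be computed with $2^n\poly(n)$ operations \cite{Ryser,Karp,Bjo12,CP15}.
Knuth \cite[Exercise 4.6.4.11]{Knuth} asked whether fewer than $2^n$ arithmetic operations
suffice for the permanent.

One line of work saves time by tabulating answers over small finite fields. Bj\"orklund
\cite{Bjo16} and Bj\"orklund, Kaski, and Williams \cite{BKW19} introduced this method, and Li
\cite{Li26} used it to reach time $2^{n-\Omega(\sqrt n)}$ for all three problems on integer
matrices. Fan and Kang \cite{FK26} recently improved this to $2^{n-\Omega(n)}$.
These algorithms use field elements as table addresses, so they do not give arithmetic circuits.

Knuth's question was answered by Curticapean \cite{Cur26}, who computes the permanent with
$O((2-\epsilon)^n)$ operations over every commutative ring. His proof rests on the Binet--Minc
identity, which is specific to the permanent. To our knowledge, such circuits for the hafnian were known only
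under a tensor rank hypothesis \cite{BKKN26}, and no unconditional bound of this kind was known for
Hamiltonian cycles.

\subsection{Our results}

We show that an exponential saving is available for every circuit whose output has bounded
degree in each variable. Throughout, time counts additions, subtractions, and multiplications
in $R$, together with bookkeeping steps. Our algorithms are deterministic and never inspect a
ring element, so each of them is also a uniform construction of division-free circuits.

\begin{theorem}\label{thm:sum}
    For every positive integer $D$ there is $\epsilon>0$ with the following property.
    Given an arithmetic circuit of size $s\geq n$ over a commutative ring, computing a polynomial
    $P(x_1,\dots,x_n)$ of degree at most $D$ in each variable, one can compute $\Sigma(P)$ in time
    $(2-\epsilon)^n s^{O_D(1)}$.
\end{theorem}

The hypothesis concerns only the output. The circuit may have any depth, may read each variable
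any number of times, and may compute polynomials of any degree at its other gates.
Some use of the circuit is unavoidable: Juma, Kabanets, Rackoff, and Shpilka \cite{JKRS09} proved
that, over any field and already for $D=2$, computing $\Sigma(P)$ from evaluations of an arbitrary
such $P$ takes $2^n$ queries.

The polynomials that inclusion--exclusion produces for $\haf$ and $\hc$ have unbounded individual
degree, so they need a second theorem. Let $A$ be a symmetric matrix indexed by
$V=[n]\times[D]\times\{0,1\}$. We call $p=(i,a)\in[n]\times[D]$ a \emph{pair} of \emph{color} $i$.
Its two \emph{vertices} are $(p,0)$ and $(p,1)$. For a set $S$ of pairs, let $V(S)$ be the set of
their vertices and let $\bm x^S=\prod_{(i,a)\in S}x_i$. Writing $A_Q$ for the principal submatrix
on $Q$, define
\[
    F_A(\bm x)=\sum_{S\subseteq[n]\times[D]}\haf\bigl(A_{V(S)}\bigr)\,\bm x^S .
\]

\begin{theorem}\label{thm:coef}
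    For every positive integer $D$ there is $\epsilon>0$ with the following property.
    Given $A$ as above and a circuit for $P$ as in Theorem~\ref{thm:sum}, one can compute the
    coefficient of $x_1\cdots x_n$ in $P\cdot F_A$ in time $(2-\epsilon)^n s^{O_D(1)}$.
\end{theorem}

Taking $P$ to be $1$ or a determinant answers Knuth's question for the other two polynomials.

\begin{corollary}\label{cor:main}
    There is an absolute constant $\epsilon>0$ such that, over every commutative ring, the hafnian
    of a symmetric $2n\times 2n$ matrix and the Hamiltonian cycle polynomial of an $n\times n$
    matrix can be computed in time $O((2-\epsilon)^n)$.
\end{corollary}

\begin{corollary}\label{cor:more}
    For every positive integer $D$ there is $\epsilon>0$ such that the following can be computed in
    time $O((2-\epsilon)^n)$, for $n\times n$ matrices over any commutative ring:
    \begin{enumerate}
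        \item the sum $\sum_{S\subseteq[n]}\det M^{(1)}_S\cdots\det M^{(D)}_S$;
        \item the sum $\sum_\sigma k^{c(\sigma)}M_\sigma$, for any integer $k$ with $|k|\leq D$;
        \item the immanant $\imm_\nu M=\sum_\sigma\chi^\nu(\sigma)M_\sigma$, for any partition
        $\nu$ of $n$ whose Durfee square has side at most $D$.
    \end{enumerate}
\end{corollary}

The first quantity normalizes a product of determinantal point processes. The second is, up to
signs, the fermionant studied in \cite{BKW19}.

\subsection{Related works}

\emph{Hafnians and Hamiltonian cycles.}
The closest works are \cite{Li26} and \cite{FK26}. We use the self-reduction of Bj\"orklund
\cite{Bjo12,Bjo16} and Li \cite{Li26}, and Li's idea of precomputing the low-order derivatives of
the hafnian at a base matrix. From Fan and Kang we take three ideas: grouping the reduced
instances by a product of Hamming codes, observing that instances in one group differ by a matrix
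of low rank, and sorting terms by the number of edges that use this difference. Like them, we
expand a low-rank hafnian in a few auxiliary variables, following \cite{Bar96,BGQ19}. They then
evaluate the resulting polynomials by tabulation on Kakeya sets. Our new ingredients,
Lemma~\ref{lem:miss} and Theorem~\ref{thm:batch}, replace that step, and they are what allows an
arbitrary circuit for $P$.

\emph{Permanents and set partitions.}
The base in Curticapean's bound was lowered to $1.9845$ by Yao, Wang, and Liu \cite{YWL26}.
Curticapean's algorithm exploits partitions with many small blocks, as earlier algorithms of
Koivisto \cite{Koi09} and Nederlof \cite{Ned16} do. Our treatment of high-order terms is in the
same spirit.

\emph{Sparse instances and decision problems.}
The refutations of the Exponential Time Hypothesis \cite{Cla26,Ope26} give subexponential
counting algorithms for sparse instances. Combined with sparsification, they decide Hamiltonicity
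in subexponential time \cite{ALSX26,KKN26}. Those sparsifications do not preserve the number of
solutions. We use none of these results.

\subsection{Technical overview}

We split the variables into $m$ \emph{outer} variables $\bm x$ and $t$ \emph{inner} variables
$\bm y$, where $t$ is a small constant fraction of $n$. We enumerate all $2^m$ outer assignments
and aim to spend only $2^{(1-\Omega(1))t}$ amortized time on each. There are three ideas.

\begin{enumerate}
    \item \emph{Trade Boolean variables for a large alphabet.}
    Hamming codes partition the outer cube into cells. A point of a cell is specified by flipping
    at most one coordinate of its center in each of $r$ blocks. So a cell is a grid with $r$
    coordinates over an alphabet of large constant size $\ell$. On this grid, only terms of $P$ of
    degree at most $D$ in each block matter, however large $\ell$ is.

    \item \emph{Find a matrix product inside the circuit.}
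    Depth reduction writes these terms as a short sum of products of low-degree factors. Each
    factor depends on a small fraction of the blocks, and each block affects at most $D$ factors.
    Hence there are two large sets of blocks that no factor connects. The sum over $\bm y$ is then
    a matrix product with inner dimension $2^t$, and Strassen's algorithm saves a power of $2^t$.
    This proves Theorem~\ref{thm:sum}.

    \item \emph{Use high order as a source of small factors.}
    Within a cell, the reduced hafnian instance changes by a matrix of low rank. Terms of low order
    in this change are handled by the first two ideas. A term of high order contains linearly many
    alternating paths, and the low rank makes it cheap to treat these paths independently. Many of
    them are short, so many avoid a common set of linear size. Multiplying the factors in a
    suitable order then keeps every intermediate table exponentially smaller than $2^t$.
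\end{enumerate}

\subsection{Discussion}

We do not achieve time $2^{o(n)}$, which remains open for all three counting problems on dense
inputs. Our values of $\epsilon$ are very small and we have not optimized them. For the permanent
alone, the bound of \cite{YWL26} is much better. For integer hafnians and Hamiltonian cycles, bit
complexity $2^{n-\Omega(n)}$ is due to \cite{FK26}; Corollary~\ref{cor:main} recovers it by working
modulo one large integer.

It would be interesting to replace the bound on individual degrees in Theorem~\ref{thm:sum} by the
assumption that the total degree is at most $n$. That would count the partitions of an $n$-element
set into members of any polynomial-size family in time $O((2-\epsilon)^n)$. Our proof does not
extend to this case, because one flipped variable can then affect every factor.

\section{Preliminaries}

\subsection{Notation}

We write $[n]=\{1,\dots,n\}$, and logarithms are binary. Rings are commutative and have an identity.
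The hafnian of the empty matrix is $1$.

A circuit has addition and multiplication gates of fan-in two, and its leaves are variables or ring
elements. Its size is the number of gates, including leaves. We regard $D$ as a constant. We assume
that size parameters exceed suitable constants, since otherwise brute force takes polynomial time.

For a tuple of variables $\bm x$, we denote by $[\bm x]f$ the coefficient in $f$ of the product of all
these variables. We write $f\equiv g$ when $f$ and $g$ agree modulo the squares of the variables
$x_i$ and $y_i$.

We often run an algorithm over a truncated polynomial ring. One operation in $R[z]/(z^{d+1})$ takes
time $\poly(d)$. One operation in $R[a_1,\dots,a_\rho]$ modulo all monomials of degree greater than $d$
takes time $\binom{d+\rho}{\rho}^2\poly(d+\rho)$.

\subsection{Inequalities for binomials}

Let $\HH$ be the binary entropy function. We use the standard bounds
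\[
    \sum_{i\leq\alpha n}\binom ni\leq 2^{\HH(\alpha)n}\quad(0<\alpha\leq 1/2),
    \qquad
    \binom ab\leq\left(\frac{\mathrm{e}a}{b}\right)^b .
\]

\subsection{Inclusion--exclusion}

\begin{lemma}\label{lem:ie}
    For every power series $f\in R[[x_1,\dots,x_m]]$,
    \[
        [\bm x]f=[z^m]\sum_{\xi\in\{0,1\}^m}(-1)^{m-|\xi|}f(z\xi),
    \]
    where $|\xi|$ is the number of ones in $\xi$.
\end{lemma}
\begin{proof}
    The sum over $\xi_i$ cancels every monomial that omits $x_i$. The only monomial of degree $m$
    that omits no variable is $x_1\cdots x_m$.
\end{proof}

\subsection{Matrix multiplication}

Strassen's algorithm \cite{Str69} works over every ring and has exponent $\log 7<2.81$. Cutting
rectangular matrices into square blocks gives the following bound.

\begin{lemma}\label{lem:mm}
    Let $N\geq 2^t$ be a power of two. An $N\times 2^t$ matrix and a $2^t\times N$ matrix can be
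    multiplied with $O(N^2\,2^{0.81t})$ ring operations.
\end{lemma}

\subsection{Depth reduction}

We need a coarse form of the depth reduction of Hyafil \cite{Hya79} and of Valiant, Skyum, Berkowitz,
and Rackoff \cite{VSBR83}. We include a proof, since we use it constructively and over arbitrary rings.

\begin{lemma}\label{lem:depth}
    Fix a positive integer $K$. Suppose a circuit of size $s$ computes $f(\bm u,\bm y)$, and let $f_d$
    be the part of $f$ of degree exactly $d$ in $\bm u$. Let $\Delta\geq 1$ and $d\leq K\Delta$.
    In time $(s+d)^{O_K(1)}$ one can write $f_d$ as a sum of products of at most $3K$ factors, each
    factor given by a circuit. Every factor is homogeneous in $\bm u$ of a specified degree at most
    $\Delta$. In each product these degrees add up to $d$, and they are positive if $d>0$.
\end{lemma}

In particular, the number of products and the sizes of the circuits are $(s+d)^{O_K(1)}$.

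\begin{proof}
    All degrees refer to $\bm u$. Replace each gate by its homogeneous components of degrees
    $0,\dots,d$, omitting those that are syntactically zero. This gives a circuit for $f_d$ of size
    $s'=O(s(d+1)^2)$ in which every gate has a formal degree. Leaves have degree $0$ or $1$, the
    children of a sum have the degree of the sum, and degrees add at a product.

    Suppose $d\geq 2$. Starting at the output, move to a child of largest degree until the degree is at
    most $2d/3$. We stop at a gate $v$ of degree $e\in(d/3,2d/3]$. Identify gates with the polynomials
    they compute, and let $w'$ be the value of gate $w$ after $v$ is replaced by zero. Then
    $w-w'=v\,h_w$, where $h_v=1$, where $h_w=0$ at all leaves other than $v$, and where at the other gates
    \[
        h_{a+b}=h_a+h_b,\qquad h_{a\cdot b}=h_a\,b+a'\,h_b .
    \]
    Thus $f_d=f_d'+vh$, where $h$ is homogeneous of degree $d-e$ and has a circuit of size $O(s')$.
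    After the zero is propagated, $f_d'$ is either syntactically zero or has a smaller circuit of the
    same form. Repeating the step expresses $f_d$ as a sum of at most $s'$ products of two homogeneous
    factors, both with degree between $d/3$ and $2d/3$.

    Apply this splitting to any factor of degree greater than $\Delta$, for as long as one exists.
    Every factor created has degree greater than $\Delta/3$. So each product undergoes fewer than $3K$
    splittings, and each splitting increases the number of products and the circuit sizes only
    polynomially.
\end{proof}

\section{Common framework}

This section contains two tools that do not involve matchings.

\subsection{Cells}

Let $\ell=2^\lambda\geq 2$ and $m=r(\ell-1)$. Divide the coordinates of $\{0,1\}^m$ into $r$
\emph{blocks}, and label the coordinates in each block by the nonzero vectors of $\mathbb F_2^\lambda$.

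\begin{definition}
    A point $c\in\{0,1\}^m$ is a \emph{center} if in every block the labels of its ones add up to zero.
    For $\bm j=(j_1,\dots,j_r)\in(\mathbb F_2^\lambda)^r$, let $c^{\bm j}$ be obtained from $c$ by
    flipping the coordinate labeled $j_b$ in block $b$, for every $b$ with $j_b\neq0$. The $\ell^r$
    points $c^{\bm j}$ form the \emph{cell} of $c$.
\end{definition}

Every $\xi\in\{0,1\}^m$ equals $c^{\bm j}$ for exactly one center $c$ and one $\bm j$, because $j_b$ must
be the sum of the labels of the ones of $\xi$ in block $b$. So the cube is partitioned into $2^m/\ell^r$
cells.

\subsection{A factor that misses many variables}

The next lemma needs no bound on individual degrees.

\begin{lemma}\label{lem:miss}
    For every $\gamma\in(0,1/2]$ there is $\eta>0$ with the following property. Let $L\subseteq[t]$
    with $|L|\geq\gamma t$, and let $G,\Psi\in R[y_1,\dots,y_t]$ be given by circuits of size at most
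    $s$, where $s\geq t$. Suppose that $\Psi$ involves no variable $y_i$ with $i\in L$, and that all its
    monomials have degree at least $\gamma t$. Then $[\bm y](G\Psi)$ can be computed in time
    $2^{(1-\eta)t}s^{O_\gamma(1)}$.
\end{lemma}

\begin{proof}
    Call a set $S\subseteq[t]$ \emph{lopsided} if
    \[
        |S|\leq\Bigl(\frac12-\frac\gamma4\Bigr)t
        \qquad\text{or}\qquad
        |S\cap L|\geq\Bigl(\frac12+\frac\gamma4\Bigr)|L| .
    \]
    Put $\eta=\frac\gamma2\bigl(1-\HH(\frac12-\frac\gamma4)\bigr)$. By the binomial bound there are at
    most $2\cdot2^{(1-2\eta)t}$ lopsided sets. Choose $\theta\in(0,1/2)$ with $2\HH(\theta)\leq\eta$.

    Set the variables indexed by $L$ to zero in the circuit for $\Psi$. These variables must all be
    supplied by $G$, so in terms of homogeneous parts
    \[
        [\bm y](G\Psi)=\sum_{|L|\leq d\leq(1-\gamma)t}[\bm y](G_d\Psi_{t-d}).
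    \]
    Fix $d$. Apply Lemma~\ref{lem:depth} to $G_d$ and to $\Psi_{t-d}$, counting the degree in all
    variables and taking $\Delta=\theta t$. Then split every factor coming from $G_d$ according to its
    degree in the variables indexed by $L$. This leaves $s^{O_\gamma(1)}$ products
    \[
        g_1\cdots g_k\,\psi_1\cdots\psi_{k'}
    \]
    of $O_\gamma(1)$ homogeneous factors of degree at most $\theta t$, with circuits of size
    $s^{O_\gamma(1)}$. The factor $g_i$ has total degree $d_i\geq1$ and degree exactly $e_i$ in the
    variables of $L$, and the factors $\psi_i$ avoid these variables. We discard a product unless
    $\sum_i e_i=|L|$.

    Order the $g_i$ by nonincreasing ratio $e_i/d_i$. We claim that every multilinear monomial in a
    prefix of the product has lopsided support. Consider $g_1\cdots g_j$. If
    $d_1+\dots+d_j\leq(\frac12-\frac\gamma4)t$, the first condition holds. Otherwise the ordering gives
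    \[
        e_1+\dots+e_j\geq\frac{d_1+\dots+d_j}{d}\,|L|
        \geq\frac{\frac12-\frac\gamma4}{1-\gamma}\,|L|
        \geq\Bigl(\frac12+\frac\gamma4\Bigr)|L| .
    \]
    A prefix that extends beyond $g_k$ has degree $|L|$ in the variables of $L$, so it satisfies the
    second condition as well. This proves the claim.

    To list the multilinear part of one factor, evaluate its circuit modulo the squares of the variables
    and the monomials of degree greater than $\theta t$. Up to polynomial factors this costs
    $2^{2\HH(\theta)t}\leq2^{(1-\eta)t}$. Now multiply the factors from left to right, keeping only
    multilinear monomials. By the claim, one multiplication examines at most
    $2\cdot2^{(1-2\eta)t}\cdot2^{\HH(\theta)t}\leq2\cdot2^{(1-\eta)t}$ pairs of monomials.
\end{proof}

\section{Self reduction for hafnian}\label{sec:self}

We give a version of the self-reduction in \cite{Bjo12,Li26,FK26} that allows colors and uses no
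division.

\subsection{Alternating walks}

For a vertex $v$, let $\bar v$ be the other vertex of its pair, and let $\col(v)$ be the color of that
pair. A term of $F_A$ consists of a set $S$ of pairs and a perfect matching of $V(S)$. If the pairs are
drawn as additional edges, the term becomes a collection of disjoint alternating cycles. Cycles with a
single pair are allowed. Every collection of disjoint alternating cycles arises exactly once.

A \emph{walk} from $v_1$ to $\bar v_k$ is a sequence $v_1,\bar v_1,\dots,v_k,\bar v_k$ with $k\geq1$.
Its weight is
\[
    \prod_{i=1}^k x_{\col(v_i)}\prod_{i=1}^{k-1}A_{\bar v_i,v_{i+1}} .
\]
It is a \emph{path} if its $k$ pairs are distinct. A path has two distinct ends, and it has the same
weight as its reverse. We repeatedly use the fact that a product of walk weights is $\equiv0$ whenever
some pair occurs twice in it.

\begin{lemma}\label{lem:circuit}
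    In polynomial time one can construct a circuit for a polynomial $\widetilde F_A\equiv F_A$.
\end{lemma}
\begin{proof}
    Order the pairs. For a pair $p$, consider the walks with at most $Dn$ pairs that start at $(p,0)$ and
    afterwards use only pairs larger than $p$. Let $z_p$ be the sum of their weights, each multiplied by
    the weight $A_{\bar v_k,(p,0)}$ of the closing edge. Iterated matrix multiplication computes $z_p$.
    Put $\widetilde F_A=\prod_p(1+z_p)$. Each alternating cycle with least pair $p$ occurs exactly once in
    $z_p$. So the terms of $\widetilde F_A$ without a repeated pair are precisely the terms of $F_A$.
\end{proof}

\subsection{Eliminating the outer colors}

Write $n=m+t$. The first $m$ colors are \emph{outer}, with variables $\bm x$ and vertex set $V_0$.
The other $t$ colors are \emph{inner}, with variables renamed $\bm y$ and vertex set $V_1$.
Let $A_{00},A_{01},A_{10},A_{11}$ be the corresponding blocks of $A$. Let $\Pi=\Pi(\bm x)$ be the
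$V_0\times V_0$ matrix whose only nonzero entries are $\Pi_{v,\bar v}=x_{\col(v)}$. Define a symmetric
matrix over $R[[\bm x]]$ by
\[
    B(\bm x)=A_{11}+A_{10}\Bigl(\sum_{k\geq0}\Pi(A_{00}\Pi)^k\Bigr)A_{01}.
\]
The matrix in parentheses sums the weights of walks in $V_0$ with given ends.

Let $R'=R[z]/(z^{m+1})$. For $\xi\in\{0,1\}^m$ define, over $R'$,
\[
    B_\xi=B(z\xi),\qquad P_\xi(\bm y)=P(z\xi,\bm y),\qquad
    \alpha_\xi=(-1)^{m-|\xi|}\widetilde F_{A_{00}}(z\xi).
\]
The series for $B_\xi$ terminates, since $\Pi(z\xi)$ is divisible by $z$. So $B_\xi$, $\alpha_\xi$, and a
circuit for $P_\xi$ can be computed in polynomial time.

\begin{lemma}\label{lem:self}
    We have
    \[
        [\bm x\bm y](PF_A)=[z^m]\sum_{\xi\in\{0,1\}^m}\alpha_\xi\cdot[\bm y]\bigl(P_\xi F_{B_\xi}\bigr).
    \]
\end{lemma}
\begin{proof}
    We first show that $F_A(\bm x,\bm y)\equiv\widetilde F_{A_{00}}(\bm x)\,F_{B(\bm x)}(\bm y)$.
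    Take a term of $F_A$ and set aside the cycles that lie in $V_0$. Deleting the inner pair edges from the
    other cycles leaves connections that match up the inner vertices used. Each connection is either a
    single edge, or a path in $V_0$ with one edge attached at each end. These are the two kinds of summands
    in an off-diagonal entry of $B(\bm x)$. We obtain a weight-preserving bijection with those terms on the
    right side in which no outer pair is repeated. All other terms are $\equiv0$.

    Now multiply by $P$, extract $[\bm y]$, and apply Lemma~\ref{lem:ie}.
\end{proof}

The next lemma is a division-free form of \cite[Lemma 3]{FK26}.

\begin{lemma}\label{lem:rank}
    Let $r\leq m$. If $\xi,c\in\{0,1\}^m$ differ in at most $r$ coordinates, then
    $B_\xi-B_c=UCU^\tp$ for matrices over $R'$, where $U$ has $2Dr$ columns and $C$ is symmetric.
    Both can be computed in polynomial time.
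\end{lemma}
\begin{proof}
    Let $W$ be the vertex set of $r$ colors that include all coordinates where $\xi$ and $c$ differ.
    Write $\Pi_0=\Pi(zc)$ and $\Pi(z\xi)=\Pi_0+\Pi_1$, so that $\Pi_1$ is supported on $W\times W$.
    Expand the series defining $B_\xi$. The words without $\Pi_1$, together with $A_{11}$, give $B_c$.
    Cutting each other word at its first and last occurrence of $\Pi_1$ gives
    $B_\xi-B_c=U'C'(U')^\tp$, where
    \[
        U'=A_{10}\sum_{k\geq0}(\Pi_0A_{00})^k,\qquad
        C'=\sum_{k\geq0}\Pi_1(Z\Pi_1)^k,\qquad
        Z=\sum_{k\geq0}A_{00}(\Pi_0A_{00})^k .
    \]
    All three series terminate. The matrix $C'$ is symmetric and supported on $W\times W$. Let $C$ be this
    block, and let $U$ consist of the columns of $U'$ indexed by $W$.
\end{proof}

\section{Data structure for circuits}

Set
\[
    k=12D^2,\qquad\gamma_D=(k+1)^{-D},\qquad C_D=D\log(k+1)+2\log(D+1).
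\]
As before, $\ell=2^\lambda$ and $m=r(\ell-1)$.

\begin{theorem}\label{thm:batch}
    Suppose that $r\geq4D$ and $\gamma_D\lambda r\geq t$. We are given a center $c$, a table
    $\omega\colon\{0,1\}^t\to R$, and a circuit of size $s\geq m+t$ for a polynomial $P(\bm x,\bm y)$ of
    degree at most $D$ in each $x_i$. Then the $\ell^r$ values
    \[
        \sum_{\upsilon\in\{0,1\}^t}\omega(\upsilon)\,P(c^{\bm j},\upsilon),
        \qquad \bm j\in(\mathbb F_2^\lambda)^r,
    \]
    can be computed in total time $\ell^r\,2^{0.81t+C_Dr}s^{O_D(1)}$.
\end{theorem}

\begin{proof}
    \emph{Reduction to products.}
    Substitute $x_i=u_i$ if $c_i=0$ and $x_i=1-u_i$ if $c_i=1$, and call the result $f(\bm u,\bm y)$.
    It has degree at most $D$ in each $u_i$. Moreover $P(c^{\bm j},\bm y)=f(\bm u^{\bm j},\bm y)$, where
    $\bm u^{\bm j}$ is the indicator vector of the flipped coordinates.

    For a polynomial $g$ and a vector $\bm e$ of $r$ nonnegative integers, let $g^{[\bm e]}$ be the part of
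    $g$ that has degree exactly $e_b$ in the variables of block $b$, for every $b$. The vector
    $\bm u^{\bm j}$ has at most one nonzero coordinate in each block. A monomial of $f$ with degree greater
    than $D$ in some block contains two different variables of that block, so it vanishes at
    $\bm u^{\bm j}$. Therefore
    \begin{equation}\label{eq:trunc}
        f(\bm u^{\bm j},\bm y)=\sum_{\bm e\in\{0,\dots,D\}^r}f^{[\bm e]}(\bm u^{\bm j},\bm y).
    \end{equation}
    This is the only place where the hypothesis on degrees is used.

    For each $d\leq Dr$, apply Lemma~\ref{lem:depth} to $f_d$ with $\Delta=r/(4D)$ and $K=4D^2$. Pad each
    product with ones, so that it has the form $g_1\cdots g_k$. Since
    \[
        (g_1\cdots g_k)^{[\bm e]}=\sum_{\bm e_1+\dots+\bm e_k=\bm e}g_1^{[\bm e_1]}\cdots g_k^{[\bm e_k]},
    \]
    the right side of \eqref{eq:trunc} becomes a sum of terms
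    \begin{equation}\label{eq:term}
        \prod_{i=1}^k g_i^{[\bm e_i]}(\bm u^{\bm j},\bm y),
        \qquad\text{where}\quad
        \sum_b e_{i,b}\leq\frac r{4D}\ \text{ for all $i$},\quad
        \sum_i e_{i,b}\leq D\ \text{ for all $b$}.
    \end{equation}
    Each block allows at most $(k+1)^D$ choices of $(e_{1,b},\dots,e_{k,b})$, so there are at most
    $(k+1)^{Dr}s^{O_D(1)}$ terms. We treat them one at a time.

    Let $T_i=\{b:e_{i,b}>0\}$. The $i$th factor of \eqref{eq:term} depends on $\bm j$ only through the
    coordinates in $T_i$. It can be evaluated at a given $\bm j$ and $\bm y=\upsilon$ in time
    $(D+1)^{2r}s^{O_D(1)}$. To do so, multiply block $b$ of $\bm u^{\bm j}$ by a new variable $v_b$,
    evaluate the circuit for $g_i$ in $R[v_1,\dots,v_r]/(v_1^{D+1},\dots,v_r^{D+1})$, and read off the
    coefficient of $\prod_bv_b^{e_{i,b}}$.

    \emph{Two sets of blocks that share no factor.}
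    The \emph{signature} of block $b$ is $\{i:b\in T_i\}$. It has at most $D$ elements, so at most
    $(k+1)^D$ signatures are possible. Hence there is a set $X$ of $a=\lceil\gamma_Dr\rceil$ blocks with a
    common signature $J$. Note that $a\leq r/13+1<r/3$, since $r\geq4$. The sets $T_i$ with $i\in J$ cover
    at most $D\cdot r/(4D)=r/4$ blocks. So we can choose a set $Y$ of $a$ blocks outside them and outside
    $X$. The factors with $i\in J$ do not depend on $\bm j_Y$, and those with $i\notin J$ do not depend on
    $\bm j_X$.

    \emph{The matrix product.}
    Fix the coordinates of $\bm j$ outside $X\cup Y$. Put $N=\ell^a$, which is at least $2^t$ by
    hypothesis. Define an $N\times2^t$ matrix and a $2^t\times N$ matrix by
    \[
        M_1(\bm j_X,\upsilon)=\omega(\upsilon)\prod_{i\in J}g_i^{[\bm e_i]}(\bm u^{\bm j},\upsilon),
        \qquad
        M_2(\upsilon,\bm j_Y)=\prod_{i\notin J}g_i^{[\bm e_i]}(\bm u^{\bm j},\upsilon).
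    \]
    The entries of $M_1M_2$ are the contributions of the term \eqref{eq:term} to $N^2$ of the required
    values. Filling the two matrices takes time $N^2(D+1)^{2r}s^{O_D(1)}$, and Lemma~\ref{lem:mm}
    multiplies them with $O(N^22^{0.81t})$ operations. There are $\ell^r/N^2$ ways to fix the other
    coordinates. Multiplying by the number of terms gives the stated bound.
\end{proof}

\section{Data structure for hafnian}

Let $B$ and $E$ be symmetric matrices indexed by $V_1$, a set of $2Dt$ vertices. In a term of $F_{B+E}$,
each matching edge takes its weight either from $B$ or from $E$. Grouping terms by the set $Q$ of vertices
covered by edges of the second kind gives
\begin{equation}\label{eq:expand}
    F_{B+E}=\sum_{h=0}^{Dt}F^{(h)}_{B,E},\qquad
    F^{(h)}_{B,E}=\sum_{\substack{Q\subseteq V_1\\|Q|=2h}}\haf(E_Q)\,\partial_QF_B,
\end{equation}
where
\[
    \partial_QF_B=\sum_{S\colon Q\subseteq V(S)}\haf\bigl(B_{V(S)\setminus Q}\bigr)\,\bm y^S
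\]
and $S$ ranges over sets of inner pairs. We call $h$ the \emph{order}. Fix a constant $\delta\in(0,1/2)$,
depending only on $D$, such that $2D\HH(\delta/D)\leq0.04$.

\subsection{Low order}

We use the notation of Section~\ref{sec:self}.

\begin{lemma}\label{lem:low}
    Let $r,\lambda,t,c$, and $P$ be as in Theorem~\ref{thm:batch}. The values
    \[
        \sum_{h\leq\delta t}[\bm y]\bigl(P_\xi F^{(h)}_{B_c,\,B_\xi-B_c}\bigr),
    \]
    for all $\xi$ in the cell of $c$, can be computed in total time $\ell^r\,2^{0.85t+C_Dr}s^{O_D(1)}$.
\end{lemma}

\begin{proof}
    By the choice of $\delta$, at most $2^{0.04t}$ sets $Q\subseteq V_1$ have size at most $2\delta t$.
    For each $\xi$, put $E=B_\xi-B_c$ and compute $\haf(E_Q)$ for all such sets of even size, using the
    recurrence
    \begin{equation}\label{eq:rec}
        \haf(E_Q)=\sum_{w\in Q\setminus\{v\}}E_{v,w}\haf\bigl(E_{Q\setminus\{v,w\}}\bigr),\qquad v=\min Q .
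    \end{equation}
    By \eqref{eq:expand}, it remains to find $[\bm y](P_\xi\,\partial_QF_{B_c})$ for all these $Q$ and all
    $\xi$ in the cell.

    Fix $Q$, and work over $R''=R'[\tau]/(\tau^{t+1})$. Lemma~\ref{lem:ie} gives
    \[
        [\bm y](P_\xi\,\partial_QF_{B_c})=[\tau^t]\sum_{\upsilon\in\{0,1\}^t}\omega(\upsilon)P(z\xi,\tau\upsilon),
        \qquad
        \omega(\upsilon)=(-1)^{t-|\upsilon|}(\partial_QF_{B_c})(\tau\upsilon).
    \]
    The table $\omega$ does not depend on $\xi$. We build it by listing the hafnians of all principal
    submatrices of $B_c$ of even size and then summing over $S$ for each $\upsilon$. This takes time
    $2^{2Dt}s^{O_D(1)}$, and $2^{2Dt}\leq2^{t/\gamma_D}\leq\ell^r$. Now apply Theorem~\ref{thm:batch} over
    $R''$ to the polynomial $P(z\bm x,\tau\bm y)$. Summing the running time over $Q$ proves the lemma.
\end{proof}

\subsection{High order}

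Terms of high order are computed separately for each point of a cell.

\begin{theorem}\label{thm:high}
    There is $\eta>0$, depending only on $\delta$, with the following property. Let $G(\bm y)$ be given by
    a circuit of size $s\geq t+\rho$ over a ring $R$. Let $B$ be a symmetric matrix indexed by $V_1$, and
    let $E=UCU^\tp$, where $U$ and the symmetric $\rho\times\rho$ matrix $C$ are given. For
    $\delta t<h\leq Dt$, one can compute $[\bm y]\bigl(GF^{(h)}_{B,E}\bigr)$ in time
    \[
        2^{(1-\eta)t}\binom{2Dt+\rho}{\rho}^2s^{O_D(1)} .
    \]
\end{theorem}

\begin{proof}
    \emph{Removing the update.}
    Introduce variables $a_1,\dots,a_\rho$ and linear forms $\beta_v=\sum_iU_{v,i}a_i$ for $v\in V_1$.
    Define an $R$-linear functional on forms of even degree by
    \[
        \mu(a_{i_1}\cdots a_{i_{2j}})=\haf\bigl((C_{i_p,i_{p'}})_{p,p'\in[2j]}\bigr).
    \]
    The recurrence \eqref{eq:rec} computes its values on all monomials of even degree at most $2h$ in time
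    $\binom{2h+\rho}{\rho}\poly(s)$. Expanding the linear forms shows that
    $\mu\bigl(\prod_{v\in Q}\beta_v\bigr)=\haf(E_Q)$. Consequently the desired value is
    $\mu\bigl([\bm y](G\Gamma)\bigr)$, where
    \[
        \Gamma=\sum_{|Q|=2h}\Bigl(\prod_{v\in Q}\beta_v\Bigr)\partial_QF_B .
    \]
    We compute the form $[\bm y](G\Gamma)$ in the ring $R^*$ obtained from $R[a_1,\dots,a_\rho]$ by
    discarding monomials of degree greater than $2h$. One operation in $R^*$ takes time
    $\binom{2Dt+\rho}{\rho}^2\poly(s)$.

    \emph{Factoring by classes of paths.}
    A term of $\Gamma$ consists of a set $S$ of pairs, a subset $Q\subseteq V(S)$ of size $2h$, and a perfect
    matching of $V(S)\setminus Q$. Together with the pair edges, this is a disjoint union of alternating
    cycles and exactly $h$ paths, whose ends form $Q$. A path from $v$ to $w$ contributes its weight with
    respect to $B$, multiplied by $\beta_v\beta_w$. Every such disjoint union occurs exactly once, where a
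    path is identified with its reverse.

    Let $q=\lceil2/\delta\rceil$, and partition $[t]$ into sets $L_1,\dots,L_q$ of size at least $t/(2q)$.
    The \emph{class} of a walk is the least $i\in[q]$ such that the walk uses no color in $L_i$. If there is
    no such $i$, the class is $0$. Let $W_i(v,w)$ be the total weight of the walks of class $i$ from $v$ to
    $w$ with at most $t$ pairs. Longer walks repeat a color and are $\equiv0$. Order the vertices, and define
    \[
        \Psi_{i,j}=[\zeta^j]\prod_{v\in V_1}\Bigl(1+\zeta\sum_{w>v}\beta_v\beta_wW_i(v,w)\Bigr).
    \]
    A dynamic program over walks that remembers which of the sets $L_i$ have been met gives circuits of size
    $2^q\poly(s)$ for all $\Psi_{i,j}$. Every collection of $j$ disjoint paths of class $i$, each with at most
    $t$ pairs, occurs once in $\Psi_{i,j}$, since each path is read from its smaller end. All other terms
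    repeat a pair. With Lemma~\ref{lem:circuit} accounting for the cycles, we get
    \begin{equation}\label{eq:classes}
        G\Gamma\equiv\sum_{h_0+\dots+h_q=h}G\,\widetilde F_B\prod_{i=0}^q\Psi_{i,h_i}.
    \end{equation}
    This sum has polynomially many terms.

    \emph{Finding a factor that misses a part.}
    A walk of class $0$ has at least $q$ pairs. So a term of \eqref{eq:classes} with $h_0>t/q$ has only
    monomials of degree greater than $t$ in $\bm y$, and we discard it. In every other term,
    $h_1+\dots+h_q>\delta t-t/q\geq\delta t/2$. Hence $h_i\geq\gamma t$ for some $i\geq1$, where
    $\gamma=\delta/(2q)$. The factor $\Psi_{i,h_i}$ involves no variable of $L_i$, all its monomials have
    degree at least $\gamma t$, and $|L_i|\geq\gamma t$. Lemma~\ref{lem:miss}, applied over $R^*$, extracts
    the coefficient of this term in $2^{(1-\eta)t}s^{O_D(1)}$ steps, where $\eta$ depends only on $\gamma$.
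\end{proof}

\section{The algorithms}

Both theorems use the same parameters, all depending only on $D$. Let $\eta$ be as in
Theorem~\ref{thm:high}. Choose an integer $\kappa$ large enough that
\begin{equation}\label{eq:kappa}
    C_D\leq0.05\kappa
    \qquad\text{and}\qquad
    4D\log\bigl(\mathrm e(\kappa+1)\bigr)\leq\eta\kappa/2 .
\end{equation}
Then put
\[
    \lambda=\kappa/\gamma_D,\qquad\ell=2^\lambda,\qquad
    r=\Bigl\lceil\frac n{\ell-1+\kappa}\Bigr\rceil,\qquad m=r(\ell-1),\qquad t=\kappa r .
\]
Here $\lambda$ is an integer, $\gamma_D\lambda r=t$, and $r\geq4D$ for large $n$. So the hypotheses of
Theorem~\ref{thm:batch} hold. Also $t=\Omega_D(n)$ and $n\leq m+t\leq n+O_D(1)$.

We may assume that $n=m+t$. Indeed, introduce the missing variables, multiply $P$ by their product, and
extend $A$ by zero rows and columns. This changes neither of the two answers.

\subsection{Proof of Theorem \ref{thm:sum}}

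Apply Theorem~\ref{thm:batch} with $\omega=1$ to each of the $2^m/\ell^r$ centers, and add up all the
values. Since the cells partition the outer cube, the result is $\Sigma(P)$. By \eqref{eq:kappa}, the
running time is
\[
    2^m\,2^{0.86t}s^{O_D(1)}=2^{n-0.14t}s^{O_D(1)}=2^{n-\Omega_D(n)}s^{O_D(1)} .
\]
\hfill\qedsymbol

\subsection{Proof of Theorem \ref{thm:coef}}

By Lemma~\ref{lem:self}, it is enough to compute $[\bm y](P_\xi F_{B_\xi})$ for every
$\xi\in\{0,1\}^m$. For each center $c$, proceed as follows.
\begin{enumerate}
    \item For every $\xi$ in the cell, compute $B_\xi$ and the factorization of $B_\xi-B_c$ from
    Lemma~\ref{lem:rank}.
    \item Use Lemma~\ref{lem:low} to compute the contributions of order $h\leq\delta t$ for the whole cell.
    \item For every $\xi$ in the cell and every $\delta t<h\leq Dt$, apply Theorem~\ref{thm:high} over $R'$
    with $G=P_\xi$, $B=B_c$, $E=B_\xi-B_c$, and $\rho=2Dr$.
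    \item For each $\xi$, add the contributions of all orders.
\end{enumerate}
Correctness follows from \eqref{eq:expand}.

We bound the time, omitting factors $s^{O_D(1)}$. Over all centers, steps (1) and (4) cost $2^m$, and step
(2) costs $2^m2^{0.9t}$. By \eqref{eq:kappa},
\[
    \binom{2Dt+2Dr}{2Dr}^2\leq\bigl(\mathrm e(\kappa+1)\bigr)^{4Dr}\leq2^{\eta t/2},
\]
so step (3) costs $2^m2^{(1-\eta/2)t}$. The total is $2^{n-\min\{0.1,\,\eta/2\}t}=2^{n-\Omega_D(n)}$.
\hfill\qedsymbol

\subsection{Proof of Corollary \ref{cor:main}}

Take $D=1$. With $P=1$ we have $[\bm x]F_A=\haf A$, after pairing the $2n$ indices arbitrarily.

For an $n\times n$ matrix $M$, let $\widehat M$ be the symmetric matrix indexed by $[n]\times\{0,1\}$ in
which the entry between $(i,0)$ and $(j,1)$ is $M_{i,j}$, and all entries within one side are zero.
With $X=\diag(x_1,\dots,x_n)$, set
\[
    \mathcal H(\bm x)=F_{\widehat M}(\bm x)=\sum_{S\subseteq[n]}\per(M_S)\,\bm x^S,\qquad
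    \mathcal E(\bm x)=\det(I+XM)=\sum_{S\subseteq[n]}\det(M_S)\,\bm x^S .
\]
The polynomial $\mathcal E$ is multilinear and has a division-free circuit of polynomial size \cite{Ber84}.
We use the identity of Goulden and Jackson \cite{GJ81},
\[
    \hc M=[\bm x]\bigl(\mathcal E(0,-x_2,\dots,-x_n)\,\mathcal H(\bm x)\bigr).
\]
To verify it, fix a permutation. Each of its cycles is supplied either by $\mathcal H$, with sign $+1$, or
by $\mathcal E$, with sign $-1$. Only the cycle through $1$ is denied the second choice. So the
contributions cancel unless that cycle is the only one.

Theorem~\ref{thm:coef} now applies to both polynomials. Decreasing $\epsilon$ absorbs the polynomial factor.
\hfill\qedsymbol

\subsection{Proof of Corollary \ref{cor:more}}

For (1), the polynomial $\det(I-X+XM^{(i)})$ is multilinear, and its value at the indicator vector of $S$ is
$\det M^{(i)}_S$. Apply Theorem~\ref{thm:sum} to the product of these $D$ polynomials.

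For the other two parts, note that a product of at most $D$ polynomials $F_{A_i}$, each with one pair per
color, equals $F_A$ for a block diagonal matrix $A$. A product of at most $D$ multilinear polynomials has
individual degree at most $D$. So Theorem~\ref{thm:coef} computes
\begin{equation}\label{eq:he}
    [\bm x]\prod_{i=1}^D\mathcal H(\tau_i\bm x)\,\mathcal E(\tau_i'\bm x)
\end{equation}
for any ring elements $\tau_i,\tau_i'$. Here we use $\mathcal H(\tau\bm x)=F_{\tau\widehat M}(\bm x)$.

Distributing the cycles of a permutation among the factors shows that the sum in (2) equals
$[\bm x]\mathcal H(\bm x)^k$ if $k\geq0$, and $[\bm x]\mathcal E(-\bm x)^{-k}$ if $k<0$. Both are instances of
\eqref{eq:he}.

For (3), evaluate symmetric functions at the eigenvalues of $XM$. Formally, send the elementary symmetric
function $e_b$ to the part of $\mathcal E$ of degree $b$. Since $\mathcal E(-\bm x)\mathcal H(\bm x)\equiv1$
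by the same cancellation of cycles, the complete symmetric function $h_a$ is sent to the part of $\mathcal H$
of degree $a$, modulo squares. The image of the Schur function $s_\nu$ has $\imm_\nu M$ as its coefficient of
$x_1\cdots x_n$ \cite{GJ92}. If the Durfee square of $\nu$ has side $d\leq D$, Giambelli's formula expresses
$s_\nu$ as a $d\times d$ determinant of hook Schur functions, and these satisfy
\[
    s_{(a+1,1^b)}=\sum_{i=0}^b(-1)^ih_{a+1+i}\,e_{b-i};
\]
see \cite[Section I.3, Example 9]{Mac95}. Thus $s_\nu$ is a signed sum of at most $D!\,n^D$ products
$\prod_{i=1}^Dh_{a_i}e_{b_i}$, where $h_0=e_0=1$. The contribution of each product is a coefficient of
\eqref{eq:he}, with the $\tau_i,\tau_i'$ treated as variables. We therefore compute \eqref{eq:he} over the
polynomial ring in these $2D$ variables truncated above degree $n$, which costs a polynomial factor.
\hfill\qedsymbol

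\end{document}
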